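\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rrm}{r_{\Rm}}

\begin{document}

\title[Shrinking GRS split at infinity]
{Splitting at infinity of shrinking gradient Ricci solitons without curvature assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every complete noncompact shrinking gradient Ricci soliton splits at infinity, in the sense of $\FF$-convergence. In dimension four we prove, with no curvature assumption, that $|\Rm|\le CR$, and we describe the smooth limits at infinity.
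\end{abstract}

\maketitle

\section{Introduction}

For a complete noncompact shrinking gradient Ricci soliton (GRS) with bounded curvature, Naber (\cite{Naber}) showed that limits along divergent integral curves of $\nabla f$ split off a line. Chow and Lu (\cite[Theorem 3.1]{ChowLu}) treated arbitrary divergent sequences. Assuming bounded curvature and $\kappa$-noncollapsing, they proved that the limit is the product of $\RR$ with a Type I ancient solution. Noncollapsing is automatic by Li and Wang (\cite{LW1}), but bounded curvature is not known in dimensions at least $4$. Later splitting theorems weaken this assumption to a bound on the scalar curvature $R$. The bound is global in Li and Zhang (\cite{LiZhang}) and in Li, Ou, Qu and Wu (\cite{LOQW}). It is imposed along one integral curve by Bertellotti and Buzano (\cite{BB}), who ask for its removal.

More is known in dimension $4$. When $R$ is bounded, Munteanu and Wang (\cite{MW15}, \cite{MW19}) proved that $|\Rm|\le CR$ and studied the ends, and Li and Zhang (\cite[Theorem 8.8]{LiZhang}) proved a canonical neighborhood theorem. Without a bound on $R$, Li and Wang (\cite{LWK}) obtained canonical neighborhoods, and then bounded curvature, for K\"ahler surfaces. Chow, Freedman, Shin and Zhang (\cite{CFSZ}) showed that curvature grows at most quadratically if the soliton is a singularity model of a compact flow. See Cao (\cite{Cao}) for a survey.

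\medskip
In this paper we remove the curvature assumptions from the splitting at infinity.
\begin{itemize}
\item In every dimension, the flow of a shrinking GRS based at a distant point $x$ is close to a product with $\RR$ at every scale $r$ with $f(x)^{-1/2}\ll r\ll f(x)^{1/2}$ (Theorem \ref{thm main}).
\item Every complete $4$-dimensional shrinking GRS satisfies $|\Rm|\le CR$. In particular its curvature grows at most quadratically (Theorem \ref{thm curvature}).
\item In dimension $4$, along any divergent sequence on which $R$ is bounded, the flow subconverges smoothly to the product of $\RR$ with a $\kappa$-solution or with $\RR^3$. The limits with $R\to\infty$ are products of $\RR$ with $\kappa$-solutions or smooth steady GRS (Theorem \ref{thm 4d}).
\end{itemize}
We do not prove that the curvature is bounded, and we do not rule out the steady limits.

As in \cite{ChowLu}, the line comes from the potential function. We pass to the limit by Bamler's theory, using the potential as a solution of the heat equation. This was done for steady GRS in \cite{BCDMZ} and \cite{CMZ}, and the closest arguments for shrinking GRS are in \cite{LWK} and \cite{BB}. The observation here is that the error term can be bounded, on average against the heat kernel, with no hypothesis on $R$. In dimension $4$ there are two further steps. We show that points of low entropy cannot occur at infinity, and that the split limits have no singular points.

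\medskip
We now fix notation and recall what we need about shrinking GRS. Let $(\cM^n,g,f)$ be complete and connected, with
\[
\Rc+\nabla^2f=\tfrac12g,\qquad R+|\nabla f|^2=f .
\]
Its entropy is $\mu=\log\int(4\pi)^{-n/2}e^{-f}d\vol$. By Chen (\cite{Chen}) we have $R\ge0$, and $R>0$ unless $\cM$ is Euclidean space. By Cao and Zhou (\cite{CaoZhou}), in the form given in \cite{LWK}, $(d(\cdot,O)-5n)_+\le2\sqrt f\le d(\cdot,O)+\sqrt{2n}$, where $O$ is a minimum point of $f$.

Put $\tau=1-t$ for $t<1$, and let $\varphi_t$ be generated by $\tau^{-1}\nabla f$ with $\varphi_0=\mathrm{id}$. Then $g(t)=\tau\varphi_t^*g$ is a Ricci flow. With $\square=\partial_t-\Delta$, the function $F=\tau f\circ\varphi_t$ satisfies
\begin{equation}\label{eq F}
\square F=-\frac n2,\quad \partial_tF=-\tau R,\quad |\nabla F|^2+\tau^2R=F,\quad \nabla^2F=\frac12g-\tau\Rc .
\end{equation}
So $\sqrt F$ is $\frac12$-Lipschitz on each time slice. By \emph{self-similarity} we mean that the flow based at $(x,t)$, rescaled by $\tau^{-1}$, is the flow based at $(\varphi_t(x),0)$.

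For a spacetime point $p$ at time $t_p$, let $d\nu_{p;t}=K\,d\vol_t$ be the conjugate heat kernel based at $p$. It is a probability measure. Write $K=(4\pi\sigma)^{-n/2}e^{-b}$ with $\sigma=t_p-t$. The Nash entropy is $\cN_p(\sigma)=\int b\,d\nu_{p;t}-\frac n2$. The curvature radius $\rrm(x,t)$ is the supremum of all $r$ such that $|\Rm|\le r^{-2}$ on $B_t(x,r)$ at all times of $[t-r^2,t+r^2]\cap(-\infty,1)$. Li and Wang (\cite{LW1}, \cite{LW2}) proved the following for all shrinking GRS.
\begin{enumerate}
\item[(H1)] $K\le e^{-\mu}(4\pi\sigma)^{-n/2}$.
\item[(H2)] $\iint d_t^2\,d\nu_{p;t}\,d\nu_{p;t}\le H_n\sigma$, where $H_n$ depends only on $n$. The Wasserstein distance $W_1$ between two conjugate heat flows of unit mass is nondecreasing in $t$.
\item[(H3)] $\cN_p$ is nonincreasing, with values in $[\mu,0]$. If $\cN_p(r^2)\ge-\varepsilon_n$, then $\rrm(p)\ge\varepsilon_nr$.
\item[(H4)] If $R\le r^{-2}$ on a ball of radius $r$, its volume is at least $\kappa r^n$, where $\kappa=\kappa(n,\mu)>0$.
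\end{enumerate}

\section{Splitting for limits of rescaled shrinking GRS}

Consider complete shrinking GRS $(\cM_i^n,g_i,f_i)$, spacetime points $p_i$, and scales $r_i>0$. The \emph{rescaled flows} are $r_i^{-2}g_i(t_{p_i}+r_i^2s)$, and $s$ will always denote rescaled time. We call the sequence $(p_i,r_i)$ \textbf{admissible} if the following hold.
\begin{enumerate}
\item The entropies are bounded below by a constant $-Y$.
\item $r_i^2/F(p_i)\to0$.
\item $\tau(p_i)^2\min\{R(p_i),r_i^{-2}\}/F(p_i)\to0$.
\end{enumerate}
These conditions are invariant under self-similarity. For $p_i=(x_i,0)$, condition 3 holds whenever $r_i^2f_i(x_i)\to\infty$, whatever the curvature is. This corresponds to condition 3 of \cite[\S2]{ChowLu}. Nothing corresponds to the bounds on $\Rm$ and $\nabla\Rc$ required there.

We assume familiarity with metric flows and $\FF$-convergence (\cite{BamC}). The next theorem lists what we use from Bamler's structure theory (\cite[\S2 and Theorem 15.50]{BamS}; part (d) is formulated as in \cite[Theorem 4.19]{FangLi}). Bamler considers closed manifolds. The theory was extended to the flows of arbitrary shrinking GRS by Li and Wang (\cite[\S6]{LW2}, in particular Theorems 6.10 and 6.12); see also \cite[Theorems 1.3, 1.4 and 1.6]{BB}.

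\begin{theorem}[Bamler; Li and Wang]\label{thm compactness}
Assume condition 1. A subsequence of the rescaled flows, with the kernels based at $p_i$, $\FF$-converges on compact time intervals to an $H_n$-concentrated metric flow $\cX$ over $(-\infty,0]$, with a conjugate heat flow $\nu_s$. The following hold.

\smallskip\noindent
\emph{(a)} $\cX_{<0}=\cR\sqcup\cS$, where $\cR$ is a Ricci flow spacetime and $\cS$ has $*$-Minkowski dimension at most $n-2$. Each $\cR_s$ is connected and has full measure, and $\cX_s$ is its metric completion. On $\cR$ we have $d\nu_s=w\,d\vol_s$ with $w>0$, and the flows and kernels converge smoothly.

\smallskip\noindent
\emph{(b)} If $n=4$ and $\cN_{p_i}(\sigma r_i^2)\to\Theta$ for every $\sigma>0$, then $\cX$ is the flow of an orbifold shrinking GRS with isolated singularities and entropy $\Theta$. Moreover $w=(4\pi|s|)^{-2}e^{-b}$, where $b$ is a potential function.

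\smallskip\noindent
\emph{(c)} If $n=4$, each tangent flow at a point $y\in\cX_{<0}$ is of the form in \emph{(b)}. The rescalings of $\cX$ and their kernels converge to it smoothly on its regular part. It is $\RR^4$ only if $y\in\cR$.

\smallskip\noindent
\emph{(d)} If a smooth function $u$ on $\cR$ satisfies $|\nabla u|=1$, $\nabla^2u=0$ and $\partial_su=0$, then $\cX_{<0}$ is isometric as a metric flow to a product $\cX'\times\RR$, with $u$ as the last coordinate.
\end{theorem}

The following lemma takes the place of the curvature bounds. Part (ii) is known for compact flows, and we include a proof for our setting.

\begin{lemma}\label{lem kernel}
Let $x$ be a point of a complete shrinking GRS with $A=f(x)>0$, and put $\nu_t=\nu_{(x,0);t}$. For $t<0$,

\smallskip\noindent
\emph{(i)} $\displaystyle\int F\,d\nu_t=A+\frac n2|t|$ \ and \ $\displaystyle\int|F-A|\,d\nu_t\le C_n\big(\sqrt{A|t|}+|t|\big)$\emph{;}

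\smallskip\noindent
\emph{(ii)} $\displaystyle\int R\,d\nu_t\le\min\Big\{R(x),\frac n{2|t|}\Big\}$\emph{;}

\smallskip\noindent
\emph{(iii)} $\displaystyle\int\Big|\frac{|\nabla F|^2}{A}-1\Big|\,d\nu_t\le C_n\Big(\sqrt{\frac{|t|}A}+\frac{|t|}A+\frac{\min\{R(x),|t|^{-1}\}}A\Big)$.
\end{lemma}

\begin{proof}
We use $\frac d{dt}\int h\,d\nu_t=\int\square h\,d\nu_t$, which holds when $h$ is constant outside a compact set.

(i) Let $\theta$ be smooth and concave, with $\theta(a)=a$ for $a\le1$ and $\theta$ constant for $a\ge3$. Since $|\nabla F|^2\le F$, the functions
\[
\square\big(k\theta(F/k)\big)=-\frac n2\theta'(F/k)-\theta''(F/k)\frac{|\nabla F|^2}k
\]
are uniformly bounded, and they tend to $-\frac n2$ as $k\to\infty$. Also $k\theta(F/k)$ increases to $F$. This gives the identity. Next,
\[
|F(y)-F(y')|\le\tfrac12d_t(y,y')\big(\sqrt{F(y)}+\sqrt{F(y')}\big).
\]
By (H2) and the Cauchy--Schwarz inequality, the double integral of the left side is at most $\big(H_n|t|\int F\,d\nu_t\big)^{1/2}$. The inequality in (i) follows.

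(ii) Let $\eta=\eta_0(F/k)$, where $\eta_0$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $t\le0$ we have $R\le F$ and $|\nabla R|\le2|\Rc||\nabla F|$. Both $R\,|\square\eta^2|$ and $|\nabla\eta||\nabla F|$ are bounded independently of $k$ and vanish where $F<k$. Hence, for each $\delta>0$,
\[
\square(\eta^2R)=2\eta^2|\Rc|^2+R\,\square\eta^2-4\eta\langle\nabla\eta,\nabla R\rangle
\ge(2-\delta)\eta^2|\Rc|^2-C_\delta\mathbf 1_{\{F\ge k\}} .
\]
Put $m(t)=\int R\,d\nu_t$, which is finite by (i). Integrate, and let $k\to\infty$ and then $\delta\to0$. For $t<t'\le0$ we obtain
\[
m(t')-m(t)\ge2\int_t^{t'}\!\!\int|\Rc|^2\,d\nu\,dt\ge\frac2n\int_t^{t'}m^2\,dt .
\]
Thus $m$ is nondecreasing, $m(0)=R(x)$, and $(-1/m)'\ge2/n$ almost everywhere on $\{m>0\}$. This proves (ii).

(iii) By (\ref{eq F}), $|\nabla F|^2-A=(F-A)-\tau^2R$. By (ii), $\tau^2m\le2m+2t^2m\le2m+n|t|$. Now apply (i) and (ii).
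\end{proof}

We can now split the limit.

\begin{theorem}\label{thm split}
If $(p_i,r_i)$ is admissible, then every limit $\cX$ given by Theorem \ref{thm compactness} splits: $\cX_{<0}\cong\cX'\times\RR$.
\end{theorem}

\begin{proof}
By self-similarity we may assume that $p_i=(x_i,0)$. Put $A_i=f_i(x_i)$ and
\[
u_i=\frac{F+\frac n2t-A_i}{r_i\sqrt{A_i}} .
\]
On the rescaled flow, $\square u_i=0$ and $|\nabla u_i|^2=|\nabla F|_{g_i(t)}^2/A_i$. Apply Lemma \ref{lem kernel} with $t=r_i^2s$. By conditions 2 and 3, locally uniformly in $s<0$,
\[
\int|u_i|\,d\nu_{p_i}\le C,\qquad\int\big||\nabla u_i|^2-1\big|\,d\nu_{p_i}\to0 .
\]
The kernels converge smoothly on $\cR$ to a positive function. So the $u_i$, transplanted to $\cR$, are locally bounded in $L^1$. By interior estimates they subconverge smoothly to a function $u$ with $\square u=0$ and $|\nabla u|=1$. Since $\square|\nabla u|^2=-2|\nabla^2u|^2$, we get $\nabla^2u=0$, and then $\partial_su=\Delta u=0$. The theorem follows from Theorem \ref{thm compactness}(d).
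\end{proof}

\begin{remark}\label{rem local}
We shall also use the pointwise computation of \cite[\S2]{ChowLu}. Let $v_i=2r_i^{-1}(\sqrt F-\sqrt{F(p_i)})$ and $\vartheta=\tau/(r_i\sqrt F)$. With norms and curvatures taken in the rescaled flow, \emph{(\ref{eq F})} gives
\[
|\nabla v_i|^2=1-\vartheta^2R,\qquad|\nabla^2v_i|\le C_n\frac{r_i}{\sqrt F}+\vartheta|\Rc|,\qquad|\partial_sv_i|=\vartheta R .
\]
Suppose that $r_i^2/F(p_i)\to0$ and $\vartheta(p_i)\to0$. Then, wherever the rescaled flows converge smoothly and the $v_i$ stay bounded, the $v_i$ subconverge to a time-independent function with parallel unit gradient.
\end{remark}

\section{Splitting at infinity of arbitrary shrinking GRS}

Our main theorem is the uniform version of Theorem \ref{thm split}.

\begin{theorem}\label{thm main}
For any $n$, $Y$ and $\varepsilon>0$ there is $\delta>0$ with the following property. Let $(\cM^n,g,f)$ be a complete shrinking GRS with $\mu\ge-Y$. Suppose that $x\in\cM$ and $r>0$ satisfy
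\[
r^2\le\delta f(x)\qquad\text{and}\qquad\min\{R(x),r^{-2}\}\le\delta f(x).
\]
Then the flow $r^{-2}g(r^2s)$, $s\in[-\varepsilon^{-1},0)$, with the kernel based at $(x,0)$, is within $\FF$-distance $\varepsilon$ of a product $\cX'\times\RR$ which is a limit as in Theorem \ref{thm compactness}.

In particular, on any complete noncompact shrinking GRS this holds with $r=1$ at every point outside the compact set $\{f\le\delta^{-1}\}$.
\end{theorem}

\begin{proof}
Counterexamples with $\delta_i\to0$ would form an admissible sequence. By Theorems \ref{thm compactness} and \ref{thm split}, a subsequence would $\FF$-converge to such a product.
\end{proof}

\begin{remark}
If $|\Rm|\le C$ and $x_i\to\infty$, then $((x_i,t_0),1)$ is admissible for each $t_0<1$. By Hamilton's compactness theorem the limit is smooth, with $|\Rm|\le C/(1-t)$. We thus recover \cite[Theorem 3.1]{ChowLu}.
\end{remark}

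\textbf{Example}. Condition 2 cannot be dropped. Let $x_i\to\infty$ and $r_i^2=f(x_i)$. By self-similarity, the rescaled flows are the original flow, based at points with $F=1$ and $t\to1$. By Lemma \ref{lem kernel}(i) the kernels do not escape to infinity. The limit is therefore the flow of the soliton itself, which does not split for the examples of Feldman, Ilmanen and Knopf (\cite{FIK}).

\medskip
We next consider the blow-up limits at the singular time defined in \cite{BB}. Given $q\in\cM$, one takes a limit $\nu_q$ of the kernels based at $(q,t_j)$ with $t_j\to1$. One then rescales the flow with $\nu_q$ about $t=1$, at scales $r_k\to0$. Since $\partial_tF\le0$, the limit $F_1(q)=\lim_{t\to1}F(q,t)\ge0$ exists.

\begin{corollary}
Let $q$ be any point of a complete shrinking GRS. If $F_1(q)>0$, every blow-up limit at $q$ splits off a line. If $F_1(q)=0$, every blow-up limit at $q$ is the soliton itself.
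\end{corollary}

\begin{proof}
For fixed $k$, the flows at scale $r_k$ based at $(q,t_j)$ converge as $j\to\infty$ to the $k$th flow of the blow-up sequence. The convergence is smooth and the kernels are uniformly concentrated, so it holds in the $\FF$-sense. Hence a blow-up limit is the limit of a sequence $((q,t_{j(k)}),r_k)$ with $1-t_{j(k)}\le r_k^2$. If $F_1(q)>0$, this sequence is admissible.

If $F_1(q)=0$, then $d_t(q,O)\le2\sqrt F+5n\sqrt\tau\to0$. The conjugate heat flow $(4\pi\tau)^{-n/2}e^{-F/\tau-\mu}d\vol_t$ is within $W_1$-distance $C\sqrt\tau$ of the point mass at $O$. By (H2) it equals $\nu_q$. It is self-similar, so the blow-up sequence is constant.
\end{proof}

In \cite[Theorem 1.6]{BB} it is assumed that $\tau R(q,t)\le L$ and $\varphi_t(q)\to\infty$. Then $F_1(q)\ge\tau\big(f(\varphi_t(q))-L\big)>0$ for $t$ near $1$, so that theorem is a special case.

\section{A curvature estimate in dimension four}

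The goal of this section is the following.

\begin{theorem}\label{thm curvature}
Let $(\cM^4,g,f)$ be a complete nonflat shrinking GRS. There are constants $c>0$ and $C_m$, depending on the soliton, such that at every spacetime point
\[
\rrm\ge cR^{-1/2}\qquad\text{and}\qquad|\nabla^m\Rm|\le C_mR^{1+m/2}\quad\text{for }m\ge0 .
\]
In particular, $|\Rm|\le C_0R\le C_0f$ on $(\cM,g)$.
\end{theorem}

We begin with the self-similar limits which split. A parallel unit vector field cannot exist around an isolated orbifold singularity, since it would give a unit vector fixed by the local group. So if a limit in Theorem \ref{thm compactness}(b) or (c) carries a function with parallel unit gradient, it is smooth and has the form $\RR\times N$. Here $N$ is a $3$-dimensional shrinking GRS. These are classified (see \cite{CCZ}), and the values of $e^\Theta$ are as follows.
\[
\begin{array}{c|cccc}
N&\RR^3&S^3/\Gamma&S^2\times\RR&(S^2\times\RR)/\mathbb Z_2\\ \hline
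e^\Theta&1&2\sqrt\pi\,e^{-3/2}/|\Gamma|&2/e&1/e
\end{array}
\]
Note that $\frac23<2/e<2\sqrt\pi e^{-3/2}<1$. If the limit is orientable and $e^\Theta\le\frac23$, it is therefore one of
\begin{equation}\label{eq models}
Z=(S^3/\Gamma)\times\RR\ \text{ with }\Gamma\ne1,\qquad Z=(S^2\times\RR^2)/\mathbb Z_2 .
\end{equation}
We write $\xi$ for the Euclidean coordinates. In the second case $\mathbb Z_2$ acts by $(\omega,\xi_1,\xi_2)\mapsto(-\omega,\xi_1,-\xi_2)$.

The next proposition is the main step. Its proof is a dimension reduction argument in the spirit of Federer and White (\cite{White}). In the models (\ref{eq models}), the points of low entropy form a single line at the final time, and $F$ is a coordinate along this line. Such points therefore cannot accumulate within a level set of $F$.

\begin{proposition}\label{prop gap}
Let $(\cM^4,g,f)$ be an orientable complete noncompact shrinking GRS. If $x_i\to\infty$ and $\sigma_i\to0$, then $\cN_{(x_i,0)}(\sigma_i)>\log\frac23$ for all large $i$.
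\end{proposition}

\begin{proof}
Suppose that this fails along a subsequence. By self-similarity and (H3), there are spacetime points $p_i$ with $\tau_i=\tau(p_i)=1/f(x_i)\to0$ and
\begin{equation}\label{eq low}
F(p_i)=1,\qquad\cN_{p_i}(\sigma)\le\log\tfrac23\quad\text{for }\sigma\ge\sigma_i\tau_i .
\end{equation}

\emph{Step 1: the choice of scale.} By Lemma \ref{lem kernel}(i), for each fixed $t<1$ the measures $\nu_{p_i;t}$ have bounded second moments. Using the monotonicity in (H2) and (H3), we pass to a subsequence such that $\nu_{p_i;t}\to\bar\nu_t$ in $W_1$ for every $t<1$, and $\cN_{p_i}(\sigma)\to\cN(\sigma)$ for every $\sigma>0$. Put $\Theta=\lim_{\sigma\to0}\cN(\sigma)\le\log\frac23$. Define
\[
D_i(\rho)=W_1\big(\nu_{p_i;1-\rho^2},\bar\nu_{1-\rho^2}\big),\qquad
\rho_i=\inf\{\rho\ge\sqrt{2\tau_i}:D_i(\rho)\le\rho\}.
\]
The function $D_i$ is nonincreasing, and $D_i(\rho)\to0$ for fixed $\rho$. Hence $\rho_i\to0$ and
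\begin{equation}\label{eq sep}
D_i(2\rho_i)\le2\rho_i,\qquad D_i(\rho_i/2)>\rho_i/2\quad\text{if }\rho_i^2\ge8\tau_i .
\end{equation}
Choose $q_i=p_{j(i)}$ with $j(i)$ so large that
\begin{equation}\label{eq qi}
\tau(q_i)=o(\rho_i^2),\quad D_{j(i)}(\rho_i/2)=o(\rho_i),\quad\cN_{q_i}(\sigma\rho_i^2)\to\Theta\ \text{ for all }\sigma>0 .
\end{equation}
The sequence $(q_i,\rho_i)$ is admissible. By Theorems \ref{thm compactness}(b) and \ref{thm split}, a subsequence of the rescaled flows converges smoothly to the shrinking flow on one of the spaces $Z$ in (\ref{eq models}).

For a Euclidean point $a$, let $w_a$ be the push-forward to $Z$ of the product of the uniform measure on the sphere with the Gaussian of center $a$ and variance $2|s|$. After a translation of $\xi_1$, the kernels of $q_i$ converge to $w_0$. We measure rescaled time by $s=(t-1)/\rho_i^2$, which changes it by $o(1)$. We may assume that the time $-\tau_i/\rho_i^2$ of $p_i$ converges to some $s_*\in[-\frac12,0]$.

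\emph{Step 2: the kernels of $p_i$ converge on $Z$.} By (\ref{eq sep}) and (\ref{eq qi}), at $s=-4$ the kernels of $p_i$ and $q_i$ are at rescaled $W_1$-distance at most $3$. So the kernels of $p_i$ lose no mass in the limit at this time. The cutoff $\chi=\eta_0(|\xi|/L)$ satisfies $|\square\chi|\le CL^{-2}$ on $Z$. The same holds for its transplant to $\cM$, on compact time intervals and for large $i$. Integrating $\square\chi$ against the kernels shows that no mass is lost at any $s<s_*$.

By (H1) and interior estimates, the kernels of $p_i$ subconverge smoothly to a positive conjugate heat solution $w$ on $Z\times(-\infty,s_*)$ of unit mass. Its variance is at most $H_4(s_*-s)$. Since $b\ge\mu$ by (H1), Fatou's lemma and (\ref{eq low}) show that the Nash entropy of $w$, based at time $s_*$, is at most $\log\frac23$ at every $s<s_*$.

\emph{Step 3: $w=w_0$.} As $s'\to s_*$, the measure $w(s')$ concentrates near a point $z(s')$. By monotonicity of $W_1$, $w$ is the limit of the conjugate heat kernels of $Z$ based at $(z(s'),s')$. These kernels are Gaussian in $\xi$, so the points $z(s')$ stay bounded.

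If $s_*<0$, then $w$ is the kernel based at a point of a smooth flow, and its Nash entropy tends to $0$ as $s\to s_*$. This contradicts Step 2. So $s_*=0$. The diameter of the sphere factor tends to $0$ as $s'\to0$, and hence $w=w_a$ for some $a$.

Let $v_i=2(\sqrt F-1)/\rho_i$. Fix $s<0$ and consider the kernel of either $p_i$ or $q_i$. By Lemma \ref{lem kernel}(i) and (H2), $F$ has mean $1+O(\rho_i^2)$ and $\sqrt F$ has variance $O(\rho_i^2)$. So $v_i$ has mean $O(\rho_i)$. The $v_i$ are $1$-Lipschitz, and thus locally bounded on $Z$. By Remark \ref{rem local} they subconverge to $\pm\xi_1+\mathrm{const}$. This limit has mean zero for both $w_0$ and $w_a$, and so $a_1=0$.

In the second case of (\ref{eq models}), suppose that $a_2\ne0$. As $s\to0$, the Gaussians centered at $(0,\pm a_2)$ separate. The Nash entropy of $w_a$ then tends to that of $S^2\times\RR^2$, which is $\log(2/e)>\log\frac23$. This again contradicts Step 2. Hence $a=0$.

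\smallskip
The kernels of $p_i$ and $q_i$ thus have the same limit and uniformly bounded variance. Their rescaled $W_1$-distance at $s=-\frac14$ therefore tends to $0$. By (\ref{eq qi}), $D_i(\rho_i/2)=o(\rho_i)$. Since $s_*=0$, we have $\rho_i^2\ge8\tau_i$ for large $i$, and this contradicts (\ref{eq sep}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm curvature}]
By Shi's estimates and self-similarity, it suffices to bound $\rrm^2R$ from below at $t=0$. Passing to a double cover, we may assume that $\cM$ is orientable. Suppose that $\rrm(x_i,0)^2R(x_i)\to0$. Then $\cM$ is noncompact and $x_i\to\infty$.

The functions $\cN_{(x_i,0)}$ are monotone with values in $[\mu,0]$. By the pigeonhole principle, after passing to a subsequence, there are scales $r_i$ and a number $\Theta$ such that
\[
\frac{\rrm(x_i,0)}{r_i}\to0,\qquad r_i^2R(x_i)\to0,\qquad\cN_{(x_i,0)}(\sigma r_i^2)\to\Theta\ \text{ for all }\sigma>0 .
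\]
By Theorem \ref{thm compactness}(b), the limit is an orbifold shrinking GRS. By Lemma \ref{lem kernel}(ii) its scalar curvature vanishes. So it is Ricci flat and its potential has Hessian $\frac12g$. It is therefore a flat cone $\RR^4/\Gamma$, and $\Theta=-\log|\Gamma|$. By (H3) we have $\Gamma\ne1$, and so $\Theta\le\log\frac12$.

This cone carries no parallel unit vector field, so no subsequence of $((x_i,0),r_i)$ is admissible. Chow, Lu and Yang (\cite{CLY}) proved that $R\ge c/f$ outside a compact set on any nonflat noncompact shrinking GRS. Hence $r_i^2/f(x_i)\to0$, and it is condition 3 that fails. This means that $R(x_i)\ge c'f(x_i)\to\infty$, so $r_i\to0$. Now Proposition \ref{prop gap} with $\sigma_i=r_i^2$ contradicts $\Theta\le\log\frac12$.
\end{proof}

\section{Smooth splitting at infinity in dimension four}

In this section $(\cM^4,g,f)$ is a fixed complete noncompact nonflat shrinking GRS. A $\kappa$-solution is a complete nonflat $3$-dimensional ancient solution which has nonnegative sectional curvature, has bounded curvature on each interval $(-\infty,s]$, and is $\kappa$-noncollapsed on all scales. By Brendle (\cite{Brendle}), a noncompact one is the Bryant soliton, the round cylinder, or a quotient of the cylinder.

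\begin{theorem}\label{thm 4d}
Let $x_i\to\infty$ and $Q_i=R(x_i)$. After passing to a subsequence, one of the following holds.

\smallskip\noindent
\emph{(i)} $Q_if(x_i)$ is bounded, and $|\Rm|\le C/f(x_i)$ on $B(x_i,c\sqrt{f(x_i)})$.

\smallskip\noindent
\emph{(ii)} $Q_if(x_i)\to\infty$ and $Q_i/f(x_i)\to0$. The flows $(\cM,Q_ig(s/Q_i),x_i)$, $s\le0$, converge in the pointed $C^\infty$ Cheeger--Gromov sense to the product of $\RR$ with a $\kappa$-solution.

\smallskip\noindent
\emph{(iii)} $Q_i/f(x_i)$ has a positive limit. The manifolds $(\cM,Q_ig,x_i)$ converge in the same sense to a smooth complete nonflat steady GRS with bounded curvature.

\smallskip
In particular, if the $Q_i$ are bounded, then $(\cM,g(t),x_i)$, $t\le0$, subconverges smoothly to the product of $\RR$ with a $\kappa$-solution or with flat $\RR^3$.
\end{theorem}

The difficulty is that, in Theorem \ref{thm split}, the factor $\cX'$ might flow through neckpinches. We exclude this by a pinching estimate. As in the convexity estimate for mean curvature flow (see \cite{HK}), we blow up along a sequence where the pinching is worst. Let $k$ denote the least sectional curvature at a point.

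\begin{lemma}\label{lem pinch}
If $RF\to\infty$ and $\tau^2R/F\to0$ along a sequence of spacetime points $q_i$, then $\liminf k(q_i)/R(q_i)\ge0$.
\end{lemma}

\begin{proof}
Let $\beta$ be the infimum of these lower limits over all such sequences. It is finite by Theorem \ref{thm curvature}. By a diagonal argument, $k/R\to\beta$ along one such sequence $q_i$. Suppose that $\beta<0$, and take $r_i=R(q_i)^{-1/2}$.

By Theorem \ref{thm curvature} and (H4), the rescaled flows subconverge smoothly on a backward parabolic neighborhood of the base point, on which we may assume $R>0$. By Remark \ref{rem local}, the limit is locally the product of an interval with a $3$-dimensional Ricci flow. Each point of this neighborhood is the limit of a sequence satisfying the hypothesis of the lemma. So $k\ge\beta R$ throughout, with equality at the base point.

Let $\lambda_1\le\lambda_2\le\lambda_3$ be the eigenvalues of the curvature operator of the $3$-dimensional factor, normalized so that their sum is $R$. The tensor $\Rm-2\beta R\,\mathrm{id}$ is nonnegative and has a null vector at the base point, where $\lambda_1=2\beta R$. Hamilton's evolution equation, applied to this vector, gives
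\[
0\ge\lambda_1^2+\lambda_2\lambda_3-\frac{\lambda_1}R\Big(\sum_j\lambda_j^2+\sum_{j<l}\lambda_j\lambda_l\Big)
=\frac{\lambda_2^2(\lambda_3-\lambda_1)+\lambda_3^2(\lambda_2-\lambda_1)}R .
\]
The right side is positive because $\lambda_1<0<\lambda_3$, a contradiction.
\end{proof}

The next lemma is a variant of a standard argument, which we include in the form we need.

\begin{lemma}\label{lem bounded}
Let $N$ be a complete $\kappa$-noncollapsed $3$-manifold with nonnegative sectional curvature and $|\nabla^m\Rm|\le C_mR^{1+m/2}$ for all $m$. Then $N$ has bounded curvature.
\end{lemma}

\begin{proof}
Suppose not. Point picking gives $y_j\to\infty$ with $P_j=R(y_j)\to\infty$ and $R\le4P_j$ on $B(y_j,jP_j^{-1/2})$. The rescalings by $P_j$ subconverge smoothly. By Toponogov's theorem the limit is $\RR\times\Sigma$ (see \cite[\S22]{Hamilton}).

On $\Sigma$ we have $R>0$, and $R^{-1/2}$ is Lipschitz. By noncollapsing, for a small $c>0$, each disc $B(z,cR(z)^{-1/2})$ has total curvature at least $c'>0$. If $\Sigma$ were noncompact, it would contain infinitely many disjoint such discs, contrary to the Cohn-Vossen inequality. So $\Sigma$ is compact.

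If $N$ has two ends, it is the product of $\RR$ with a compact surface, and its curvature is bounded. So $N$ has one end. Let $\psi$ be the supremum of the convex Busemann functions of the rays from a fixed point (\cite{CG}). It is convex, proper and $1$-Lipschitz, and from each point it increases at unit rate along some ray. For large $a$ the level sets $\{\psi=a\}$ are connected. By the Sharafutdinov retraction (\cite{Shar}), their diameters are positive and nondecreasing in $a$.

The functions $P_j^{1/2}(\psi-\psi(y_j))$ subconverge to a convex function on $\RR\times\Sigma$. As $\Sigma$ is compact, this function depends only on the $\RR$-coordinate. It is not constant on any interval, so its zero set is compact. Hence $\{\psi=\psi(y_j)\}$ has diameter $O(P_j^{-1/2})$, a contradiction.
\end{proof}

\begin{proposition}\label{prop smooth}
For any admissible sequence $(p_i,r_i)$ in the flow of $\cM$, the limit $\cX$ has $\cS=\emptyset$. For $s<0$ it is the product of $\RR$ with a $\kappa$-solution or with flat $\RR^3$.
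\end{proposition}

\begin{proof}
\emph{Step 1: the sectional curvature of $\cR$ is nonnegative.} Let $y\in\cR$. If $R(y)=0$, then $\Rm(y)=0$ by Theorem \ref{thm curvature}. Suppose that $R(y)>0$. By Lemma \ref{lem kernel}(ii), $r_i^2R(p_i)$ stays away from $0$. Condition 3 then says that $\tau(p_i)^2/(r_i^2F(p_i))\to0$.

Let $q_i$ be the points corresponding to $y$. Then $R(q_i)$ is comparable to $r_i^{-2}$ and $\tau(q_i)\le\tau(p_i)+Cr_i^2$. Also $F(q_i)/F(p_i)\to1$, since the functions $u_i$ of Theorem \ref{thm split} converge. So Lemma \ref{lem pinch} applies to $q_i$, and $k(y)\ge0$.

\emph{Step 2: $\cS_s=\emptyset$ for almost every $s$.} By Theorem \ref{thm split}, $\cS$ is invariant under translation in the $\RR$ factor. By Theorem \ref{thm compactness}(a), each bounded part of $\cS$ can be covered by $O(r^{-5/2})$ $P^*$-parabolic balls of radius $r$. On such a ball the time varies by at most $2r^2$. The $\RR$-coordinate varies by at most $2r$, because it is the mean of the $\RR$-coordinate under the kernel.

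Fix a bounded part of $\cS$, and suppose that it contains points at $m$ times which are more than $2r^2$ apart. The unit segments in the $\RR$ direction through these points lie in a slightly larger bounded part of $\cS$, and they require at least $m/(2r)$ balls. So $m=O(r^{-3/2})$, and the set of these times has measure $O(r^{1/2})$. Let $r\to0$ and exhaust $\cS$ by bounded parts.

\emph{Step 3: $\cS=\emptyset$.} Suppose that $y\in\cS_{s_0}$. A tangent flow at $y$ inherits a function with parallel unit gradient. By Theorem \ref{thm compactness}(c), it is $\RR\times N$ for a nonflat $3$-dimensional shrinking GRS $N$. So its volume growth is at most quadratic.

Fix $\omega>0$. By smooth convergence to the tangent flow, there are $L$ and arbitrarily small $\delta$ with the following property. For each $s\in[s_0-2\delta^2,s_0-\delta^2]$ there is $z\in\cR_s$ with
\[
\vol B_s(z,\delta L)\le\omega(\delta L)^4,\qquad\nu_{y;s}\big(B_s(z,\delta L)\big)\ge\tfrac12 .
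\]
For small $\delta$, concentration of $\nu_{y;s}$ gives $W_1(\delta_z,\nu_{y;s})\le1$, where $\delta_z$ is the point mass at $z$. By monotonicity, $W_1(\nu_{y;s},\nu_s)\le W_1(\delta_y,\nu_{s_0})$. Hence $\nu_s(B_s(z,D))\ge\frac12$ for a number $D\ge1$ which depends only on $y$. By (H1), $\vol B_s(z,D)\ge c$, where $c>0$ depends only on $\mu$ and $s_0$.

By Step 2 we may choose $s$ so that $\cX_s$ is a complete smooth manifold. By Step 1 and the Bishop--Gromov inequality, $\omega\ge cD^{-4}$. This is false for small $\omega$.

\emph{Step 4: $\cX_{<0}$ is a classical flow.} Each slice is now a complete product $\RR\times N_s$. Theorem \ref{thm curvature} and (H4) pass to the limit, so each $N_s$ has bounded curvature by Lemma \ref{lem bounded}.

Fix $s<0$ and $y\in\cR_s$. By Theorem \ref{thm curvature}, the rescaled flows have bounded curvature on arbitrarily large balls about the points corresponding to $y$, on a two-sided time interval about $s$. For large $i$, the bound and the interval do not depend on the radius. By Hamilton's compactness theorem, they subconverge to a complete flow with bounded curvature. At times near $s$, the slices of $\cX$ are pointed limits of the same slices, so $\cX$ agrees with this flow near time $s$.

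Thus $\cX_{<0}$ is a complete ancient solution with bounded curvature on compact time intervals. By Hamilton's Harnack inequality, its curvature is bounded on each $(-\infty,s]$. It is $\kappa$-noncollapsed on all scales by (H4). In particular, if it is flat, it is $\RR^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm 4d}]
Since $R\le f$, a subsequence falls into one of the three ranges. In the first, the conclusion follows from Theorem \ref{thm curvature}.

In the second, $((x_i,0),Q_i^{-1/2})$ is admissible. By Proposition \ref{prop smooth}, the rescaled flows converge smoothly for $s<0$ to $\RR\times N$. It remains to locate the base point and to reach $s=0$. By Theorem \ref{thm curvature} and (H4), the rescaled flows have bounded geometry on a parabolic neighborhood of $(x_i,0)$ of fixed size. Take a cutoff $\chi$ supported in the corresponding ball, with $\chi(x_i)=1$ and $|\square\chi|\le C$. Integrating against the kernel shows that the ball carries at least half of its mass for $-\delta\le s<0$, with $\delta$ fixed. So the worldlines of $x_i$ subconverge to that of a point $z\in\RR\times N$. Since $|\partial_sR|\le CR^2$, we have $R(z,s)\to1$ as $s\to0$.

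Hence $N$ is a $\kappa$-solution whose curvature stays bounded at one point as $s\to0$. Its curvature then stays bounded everywhere. For noncompact $N$ this follows from Brendle's classification. For compact $N$ it follows from Perelman's compactness theorem (\cite[\S11.7]{Perelman}), since the diameter is nonincreasing. Applying Theorem \ref{thm curvature} at a rescaled time close to $0$, we bound the curvature of the rescaled flows up to $s=0$ on each compact subset of $\RR\times N$, by a constant independent of the subset. So the convergence is smooth on $(-\infty,0]$.

In the third range, $f/f(x_i)\to1$ on balls of fixed radius for $Q_ig$. There $R\le f\le CQ_i$. By Theorem \ref{thm curvature} and (H4), the manifolds subconverge smoothly to a complete limit with bounded curvature, and $R=1$ at the base point. The functions $f-f(x_i)$ have bounded gradient for $Q_ig$, and $\Rc+\nabla^2f=(2Q_i)^{-1}\cdot Q_ig$. Since $Q_i\to\infty$, the limit is a steady GRS. (Such limits were known in general only as orbifolds; see \cite[\S3]{LWK}.)

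Finally, suppose that the $Q_i$ are bounded. If they have a positive limit, we are in case (ii). If $Q_i\to0$, then $\rrm(x_i,0)\to\infty$ by Theorem \ref{thm curvature}, and the limit is $\RR^4$ by (H4).
\end{proof}

\end{document}
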